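# The independence ratio of Erdős–Rényi random graphs beyond the Karp–Sipser threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $c\le \mathrm e$, leaf removal finds an almost maximum independent set of $\mathrm G[n,c/n]$ and yields an explicit formula for the independence ratio. We show that the optimization problem itself has a phase transition at $c=\mathrm e$, and that this transition is of third order: as $c\downarrow \mathrm e$, the independence ratio falls below the Karp–Sipser formula by $(\mathrm{Cst}+o(1))(c-\mathrm e)^3$, with $0<\mathrm{Cst}<\infty$. After an explicit normalization, the constant is the same for all configuration models with a nondegenerate Karp–Sipser transition. We also prove that replica symmetry is broken for every $c>\mathrm e$, as predicted by Weigt and Hartmann. The main tool is a renormalization of the Karp–Sipser core.

## 1 Introduction

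**Leaf removal and independent sets.** We write $\operatorname{ind}(\mathfrak g)$ for the largest size of an independent set in a graph $\mathfrak g$. Any given leaf belongs to some independent set of this size, so one may select it and delete it with its neighbour at no cost. The Karp–Sipser algorithm repeats this move and selects isolated vertices as they appear. The graph on which it gets stuck is the *Karp–Sipser core*.

For the Erdős–Rényi graph $\mathrm G[n,c/n]$, the core has $o(n)$ vertices if $c\le\mathrm e$ and order $n$ vertices if $c>\mathrm e$ [KS81, AFP98]. Budzinski and Contat [BC24], building on [BCC22], showed that it has order $n^{3/5}$ vertices at $c=\mathrm e$, as conjectured in [BG01].

For every $c$, the ratio $\operatorname{ind}(\mathrm G[n,c/n])/n$ converges in probability to a constant $\alpha(c)$ [BGT13]. For $c\le \mathrm e$, the analysis of the algorithm shows that $\alpha(c)$ equals
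$$\alpha_{\rm KS}(c)=\frac{2W+W^2}{2c},\qquad\text{where } W\mathrm e^W=c. \tag{1}$$

**The supercritical regime.** These results locate the point where one algorithm fails. Since $\alpha_{\rm KS}$ is analytic on $(0,\infty)$, they do not say whether anything happens to $\alpha$ there. Using the replica method, Weigt and Hartmann [WH00, WH01] predicted that $c=\mathrm e$ is the onset of a spin glass phase, in which (1) stops being exact. We confirm this and determine $\alpha$ to third order.

**Theorem 1.** *There is a constant $\kappa\in[1/6,\infty)$ such that, as $c\downarrow\mathrm e$,*
$$\alpha(c)=\alpha_{\rm KS}(c)-\Big(\frac{\kappa}{8\mathrm e^4}+o(1)\Big)(c-\mathrm e)^3 .$$
*Moreover, for every $c>\mathrm e$ we have $\alpha(c)\le \frac{(1+\log c)^2+2}{4c}<\alpha_{\rm KS}(c)$.*

Thus the expansions of $\alpha$ on the two sides of $\mathrm e$ agree to second order and differ at third order. The same constant $\kappa$ governs general degree distributions (Theorem 3 in Section 2.1).

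The failure of (1) does not by itself mean that replica symmetry is broken, because there are other replica symmetric formulas. For a probability measure $\pi$ on $[0,1]$, let $\xi_1,\xi_2,\dots$ be i.i.d. with law $\pi$. Let $P$ be an independent Poisson variable with mean $c$, and set $S=\xi_1+\dots+\xi_P$. Define
$$\Phi_c(\pi)=\mathbb E[(1-S)_+]+\frac c2\,\mathbb E[\min(\xi_1,\xi_2)],\qquad \alpha_{\rm RS}(c)=\min_\pi\Phi_c(\pi). \tag{2}$$
Formula (1) corresponds to the Bernoulli law with parameter $W/c$.

The *hard-core model* with fugacity $\lambda$ is the random independent set $I$ with law proportional to $\lambda^{|I|}$. We write $\sigma_i=\mathbf 1_{i\in I}$. The *backbone* of a graph is the intersection of its maximum independent sets.

**Theorem 2.** *We have $\alpha(c)=\alpha_{\rm RS}(c)$ for $c\le \mathrm e$. For every $c>\mathrm e$, the following hold.*

1. *No replica symmetric formula is exact: $\alpha(c)<\alpha_{\rm RS}(c)$.*
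2. *For all large enough $\lambda$, the hard-core model on $\mathrm G[n,c/n]$ has long-range correlations:*
$$\limsup_{n\to\infty}\frac1{n^2}\sum_{i,j}\mathbb E\big[\operatorname{Cov}(\sigma_i,\sigma_j)^2\big]>0,$$
*where the covariances are taken conditionally on the graph.*
3. *The proportion $b_n$ of vertices in the backbone of $\mathrm G[n,c/n]$ is not self-averaging: $\limsup_n\operatorname{Var}(b_n)>0$.*

**Ideas of the proof and structure of the paper.** For $c=\mathrm e+\delta$, the core has about $\delta n$ vertices, of which about $\delta^{3/2}n$ have degree at least $3$. Discarding the latter gives $\alpha$ only up to an error $O(\delta^{3/2})$. To reach the order $\delta^3$, we keep reducing the graph after the algorithm has stopped.

We encode a configuration model by the graph of the generating function $g$ of its size-biased degrees. The Karp–Sipser formula is then an area, and we study the *defect* between this area and the true independence ratio (Section 2). Besides removing leaves, one can *fold* a vertex of degree $2$ by merging its two neighbours. Both operations act on the curve by affine maps, and they multiply the defect by the same factor as areas (Section 3). Together they zoom in on a small arc of the curve.

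Near the threshold, the zoomed arc is close to the parabola $g(x)=(1-\sqrt{1-x})^2$. This is a fixed point of the zoom, and it describes a degree distribution with a heavy tail. So once the core is folded, it contains many vertices of large degree. Maximum independent sets almost avoid these vertices (Lemma 2). Deleting them creates new leaves, which allows us to zoom again.

In Section 4 we iterate this until about $\delta^3n$ half-edges remain, and we show that the errors are summable over the scales. Section 5 returns to Erdős–Rényi graphs and proves Theorems 1 and 2. For Theorem 2, we show that every minimizer in (2) is unstable as soon as $c>\mathrm e$.

**Comparison with previous works.** The papers [BCC22, BC24] describe the critical core, and they also work scale by scale near the end of the algorithm. They do not address the independence number of the core. Weighted independent sets were treated in [GNS06] in regimes with decay of correlations. The independence ratio of random regular graphs of large degree was found in [DSS16]. The Mézard–Parisi formula was recently proved for classes of diluted models [O26, P26]. It is an infimum over hierarchical trial laws, and it does not by itself locate a transition or give its order.

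Cubic laws are known for MAX-CUT and MAX 2-SAT just above their thresholds [CGHS04, GKK18]. For MAX-CUT, the exponent $3$ is that of the kernel of the giant component. Here the kernel of the core is much larger than the defect.

Several of our tools are classical.

- Proposition 1 is a weighted, zero-temperature form of the interpolation bounds of [FL03, PT04, LO18], proved with the random walk of Salez [S16]. The explicit bound in Theorem 1 is a direct application of it.
- Folding comes from exact algorithms [CKJ01]. Combining such reductions with the deletion of high-degree vertices is a known heuristic [D+16]; see [C16] for a related algorithm on regular graphs.
- Detecting an instability by perturbing an interpolation bound goes back to Toninelli [T02].
- The third item of Theorem 2 is related to the "long-range frustration" proposed by Zhou [Z05].

To our knowledge, the finiteness, existence and universality of $\kappa$ are new, and so is the proof of replica symmetry breaking on the whole range $c>\mathrm e$. We obtain $\kappa$ as a limit and not in closed form. In all our results, $n\to\infty$ is taken first.

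## 2 Configuration models with dead half-edges

### 2.1 Definitions

We rely on the following theorem of Salez [S16, Theorem 1]. Consider configuration models on $n$ vertices whose degree distribution converges to $p=(p_k)_{k\ge0}$ and whose mean degree converges to $\bar p=\sum_k kp_k<\infty$. Then $\operatorname{ind}/n$ converges almost surely to a constant $\alpha(p)$ that depends only on $p$.

**Configurations and profiles.** A *configuration* of size $N$ consists of an even number $N$ of half-edges and a family of disjoint nonempty sets of half-edges, called vertices. The degree of a vertex is its cardinality. A half-edge that lies in no vertex is *dead*, and *killing* a vertex means declaring its half-edges dead.

We pair the $N$ half-edges uniformly at random and erase the pairs that contain a dead half-edge. In the resulting multigraph, vertices with a loop are not allowed in independent sets.

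A *profile* is a power series $g(x)=\sum_{k\ge0}g_kx^k$ with $g_k\ge0$ and $g(1)\le1$. A sequence of configurations with $N\to\infty$ *has profile $g$* if, for each $k$, the vertices of degree $k+1$ contain $(g_k+o(1))N$ half-edges. We write $g^{[d]}=\sum_{k<d}g_kx^k$. This corresponds to killing the vertices of degree larger than $d$.

**Lemma 1.** *Along any sequence with profile $g$, the ratio $\mathbb E[\operatorname{ind}]/N$ converges to a number $\mathcal I(g)$ that depends only on $g$.*

*Proof.* Suppose first that the degrees are bounded, and reveal the partners of the dead half-edges. What remains is an ordinary configuration model. Its degree distribution converges in probability to a binomial thinning of the initial one, so Salez's theorem applies. In general, killing the vertices of degree larger than $d$ changes $\operatorname{ind}$ by at most $N/d$, and we let $d\to\infty$. ∎

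**The defect.** Let $x_*=x_*(g)$ be the solution in $[0,1]$ of $x+g(x)=1$. We set
$$\mathcal A(g)=\int_0^1\min(g(x),1-x)\,\mathrm dx=\min_{0\le x\le1}\Big(\int_0^xg+\frac{(1-x)^2}2\Big),\qquad \mathcal D(g)=\mathcal A(g)-\mathcal I(g). \tag{3}$$
The minimum is attained at $x_*$.

If $\tilde g\le g$ coefficientwise, then both $\mathcal I(g)-\mathcal I(\tilde g)$ and $\mathcal A(g)-\mathcal A(\tilde g)$ lie between $0$ and $\sum_k(g_k-\tilde g_k)/(k+1)$. For $\mathcal I$, this follows by killing vertices. Comparing two arbitrary profiles with their coefficientwise minimum, we obtain
$$|\mathcal D(g)-\mathcal D(\tilde g)|\le\sum_{k\ge0}\frac{|g_k-\tilde g_k|}{k+1}. \tag{4}$$
In particular, $\mathcal D$ is continuous for coefficientwise convergence.

A degree distribution $p$ with $0<\bar p<\infty$ has profile $g_p(x)=\sum_k kp_kx^{k-1}/\bar p$, and $\alpha(p)=p_0+\bar p\,\mathcal I(g_p)$. We define $\alpha_{\rm KS}(p)=p_0+\bar p\,\mathcal A(g_p)$. We call $p$ *critical* if

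- the only fixed point in $[0,1]$ of the second iterate of $x\mapsto1-g_p(x)$ is $x_*$;
- $g_p'(x_*)=1$ and $2g_p'''(x_*)<3g_p''(x_*)^2$.

The last inequality is a nondegeneracy condition, and it forces $g_p''(x_*)>0$. The Poisson law with mean $\mathrm e$ is critical (Section 5.1), and so is the critical model with degrees at most $3$ studied in [BCC22].

**Theorem 3.** *There is an absolute constant $\kappa\in[1/6,\infty)$ with the following property. Let $p$ be critical, and let $p^j\to p$ pointwise with $\bar p^{\,j}\to\bar p$. Assume that $\varepsilon_j:=g_{p^j}'(x_*(g_{p^j}))-1$ is positive. Then, as $j\to\infty$,*
$$\alpha_{\rm KS}(p^j)-\alpha(p^j)=(\kappa+o(1))\,\frac{\bar p}{g_p''(x_*)^2}\,\varepsilon_j^3 .$$

### 2.2 An interpolation bound

A *trial field* is a pair of random variables $(\omega,\xi)$ with $\xi\in[0,1]$. We call $\omega$ the label. Given i.i.d. copies $(\omega_i,\xi_i)$, let $\mathbb E'$ denote integration over the $\xi_i$ only, conditionally on the labels and on all other randomness. For $m>0$, we write
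$$\mathcal E_m[X]=\frac1m\,\mathbb E\log\mathbb E'\mathrm e^{mX}.$$
If $\omega=\xi$, then $\mathcal E_m$ is the ordinary expectation.

**Proposition 1.** *Let $B\ge1$, give a weight $w_k\in[0,B]$ to the vertices of degree $k$, and let $\operatorname{ind}_w$ be the maximum weight of an independent set. For any trial field, any $m>0$ and any sequence with profile $g$,*
$$\limsup_{N\to\infty}\frac{\mathbb E[\operatorname{ind}_w]}N\le\sum_{k\ge1}\frac{g_{k-1}}k\,\mathcal E_m\big[(w_k-\xi_1-\dots-\xi_k)_+\big]-\frac12\,\mathcal E_m\big[-\min(\xi_1,\xi_2)\big]. \tag{5}$$

*Proof.* Form $r$ uniformly random pairs of half-edges, and attach independent trial fields to $l$ other uniformly chosen half-edges. The remaining $q=N-2r-l$ half-edges are *free*. Subtract from the weight of each vertex the fields $\xi$ attached to it. Let $H\ge0$ be the maximum weight of an independent set in this graph, and put $f(r,l)=\mathcal E_m[H]$.

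For a free half-edge $i$, let $h_i\in[0,B]$ be the decrease of $H$ when its vertex is forbidden, with $h_i=0$ if $i$ is dead. Pairing $i$ with $j$ lowers $H$ by exactly $\min(h_i,h_j)$. Attaching a field $\xi$ to $i$ lowers it by exactly $\min(h_i,\xi)$.

Let $\langle\cdot\rangle$ be $\mathbb E'$ tilted by $\mathrm e^{mH}$. Put $\psi_i(t)=\mathbf 1_{h_i>t}$ and $\psi_\omega(t)=\mathbb P(\xi>t\mid\omega)$, and define
$$(\psi,\psi')=\Big\langle\int_0^\infty m\mathrm e^{-mt}\psi(t)\psi'(t)\,\mathrm dt\Big\rangle,\qquad L(\psi,\psi')=-\frac1m\log\big(1-(\psi,\psi')\big).$$
On these functions, $L$ takes values in $[0,B]$. It is a positive semidefinite kernel, because it is a power series with nonnegative coefficients in a scalar product.

For distinct uniform free half-edges $i,j$ and new independent labels $\omega,\omega'$, we have
$$f(r+1,l)-f(r,l)=-\mathbb E L(\psi_i,\psi_j),\qquad f(r,l+1)-f(r,l)=-\mathbb EL(\psi_i,\psi_\omega),$$
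and $\Theta:=\mathbb EL(\psi_\omega,\psi_{\omega'})=-\mathcal E_m[-\min(\xi_1,\xi_2)]$. If $i$ and $j$ were independent, positivity would give $\mathbb EL(\psi_i,\psi_j)-2\mathbb EL(\psi_i,\psi_\omega)+\Theta\ge0$. Requiring $i\neq j$ changes this by $O(B/q)$. Hence
$$\tfrac12\big(f(r+1,l)+f(r,l)\big)\le f(r,l+1)+\Theta/2+O(B/q). \tag{6}$$

Let $Q=\lfloor N^{2/3}\rfloor$. Start a walk at $(0,N-Q)$ which jumps from $(r,l+1)$ to $(r,l)$ or to $(r+1,l)$ with equal probabilities. Stop it when $l=0$ or $q\le Q/2$. The number $q$ performs at most $N$ steps of a simple random walk started at $Q$, so the walk stops at $l=0$ with probability $1-o(1)$.

Since $f\ge0$ and $f(r,0)\ge\mathbb E[\operatorname{ind}_w]$, summing (6) along the walk gives
$$(1-o(1))\,\mathbb E[\operatorname{ind}_w]\le f(0,N-Q)+N\Theta/2+o(N).$$
Finally, $f(0,N-Q)\le f(0,N)+Q$. The quantity $f(0,N)$ is a sum over the vertices, and $f(0,N)/N$ converges to the series in (5). ∎

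Taking unit weights and $\omega=\xi$ Bernoulli with parameter $1-x_*$ shows that $0\le\mathcal D(g)\le1/2$ for every profile.

### 2.3 Killing the vertices of large degree

The next lemma is the only approximation that we make on graphs. Its main error term is proportional to the defect, which will be far smaller than the number of killed vertices.

**Lemma 2.** *There are absolute constants $C,\gamma>0$ such that, for every profile $g$ and every $d\ge1$ with $g^{[d]}(4/5)\ge1/5$,*
$$\big|\mathcal D(g)-\mathcal D(g^{[d]})\big|\le\frac{10}d\,\mathcal D(g)+C\mathrm e^{-\gamma d}.$$

*Proof.* Let $x=x_*(g^{[d]})$, so that $x\le4/5$. By (3), we have $0\le\mathcal A(g)-\mathcal A(g^{[d]})\le(4/5)^d$. It remains to bound $\Delta=\mathcal I(g)-\mathcal I(g^{[d]})\ge0$.

Take $w_k=1$ for $k\le d$ and $w_k=1+d/10$ for $k>d$. In a maximum independent set, the number of vertices of degree larger than $d$ is at least the loss caused by killing all such vertices. Therefore the left-hand side of (5) is at least $\mathcal I(g)+d\Delta/10$.

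Now apply Proposition 1 with $\omega=\xi$ Bernoulli with parameter $1-x\ge1/5$. The terms with $k\le d$ and the last term add up to $\mathcal A(g^{[d]})$. By Hoeffding's inequality, the terms with $k>d$ add up to at most
$$\mathbb P\big(\mathrm{Bin}(d,1/5)<1+d/10\big)\le C\mathrm e^{-\gamma d}.$$
Hence $d\Delta/10\le\mathcal D(g)+C\mathrm e^{-\gamma d}$, and the lemma follows. ∎

## 3 Exact reductions

### 3.1 Three operations on profiles

**Lemma 3.** *Let $g$ be a profile. In each of the following cases, $\tilde g$ is a profile and $\mathcal D(g)=J\,\mathcal D(\tilde g)$.*

**(D)** *Dead half-edges. If $0\le\rho\le1-g(1)$ and $\rho<1$, take*
$$\tilde g(x)=\frac{g(\rho+(1-\rho)x)}{1-\rho},\qquad J=(1-\rho)^2.$$

**(L)** *Leaves. If $\ell=g(0)<1$, take*
$$\tilde g(x)=\frac{g((1-\ell)x)-\ell}{1-\ell},\qquad J=(1-\ell)^2.$$

**(F)** *Folding. If $g(0)=0$ and $a=g'(0)<1$, take $J=\frac{1-a}{1+a}$ and let $\tilde g$ be the unique formal series with $\tilde g(0)=0$ and*
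$$\tilde g=\sum_{k\ge2}\frac{g_k}{1-a}\Big(\frac{x+a\tilde g}{1+a}\Big)^k. \tag{7}$$

*Proof.* We use the configuration with $\lfloor g_kN/(k+1)\rfloor$ vertices of degree $k+1$ for each $k$. In each case we build a new configuration of size $(J+o(1))N$ and profile $\tilde g$, whose pairing is conditionally uniform. We show that $\operatorname{ind}$ drops by $(\Delta+o(1))N$ for an explicit $\Delta$. Then $\mathcal I(g)=\Delta+J\mathcal I(\tilde g)$, and it remains to check that $\mathcal A(g)=\Delta+J\mathcal A(\tilde g)$.

All the counts below hold in probability. They follow by computing two moments, since bounded explorations from one or two uniform half-edges converge to independent branching processes. We denote by $\Omega(g)=\{(x,y):x\ge0,\ 0\le y\le\min(g(x),1-x)\}$ the region whose area is $\mathcal A(g)$.

**(D)** Choose $\lfloor\rho N\rfloor$ dead half-edges and remove them with their partners. Each other half-edge is lost with probability $\rho+o(1)$, asymptotically independently. This gives the stated $J$ and $\tilde g$. The vertices that lose all their half-edges are isolated, and they give $\Delta=\int_0^\rho g$.

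Since $g\le1-\rho$ on $[0,1]$, this is the area of $\Omega(g)\cap\{x\le\rho\}$. The rest of $\Omega(g)$ is the image of $\Omega(\tilde g)$ under $(x,y)\mapsto(\rho+(1-\rho)x,(1-\rho)y)$, which has determinant $J$.

**(L)** Some maximum independent set contains all the leaves, except for one end of each edge that joins two leaves. This gives $\Delta=\ell-\ell^2/2$. Remove the half-edges of the leaves with their partners, and kill the neighbours of the leaves. A vertex of degree $k+1\ge2$ survives with probability $(1-\ell)^{k+1}+o(1)$, which gives $J$ and $\tilde g$.

Here $\Delta$ is the area of $\Omega(g)\cap\{y\le\ell\}$. The rest of $\Omega(g)$ is the image of $\Omega(\tilde g)$ under $(x,y)\mapsto((1-\ell)x,\ell+(1-\ell)y)$.

**(F)** Cycles made of vertices of degree $2$ contain $o(N)$ vertices, and we discard them. The other half-edges form *chains*. A chain passes through $j\ge0$ vertices of degree $2$, and each of its two ends is dead or belongs to a vertex of degree at least $3$. We call the chain odd or even according to the parity of $j$.

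There are $(1-a+o(1))N/2$ chains. Seen from one end, $j$ has asymptotic law $(1-a)a^j$ and is independent of the other end. So a chain is even with probability $1/(1+a)$, and
$$\sum_{\rm chains}\lceil j/2\rceil=(\Delta+o(1))N,\qquad \Delta=\frac{1-a}2\cdot\frac a{1-a^2}=\frac a{2(1+a)}.$$

Fix the set $U$ of occupied vertices of degree at least $3$. Let $\sigma,\sigma'\in\{0,1\}$ indicate whether the two ends of a chain lie in $U$. The largest number of its inner vertices that can be occupied is

- $\lceil j/2\rceil-\max(\sigma,\sigma')$ if $j$ is odd,
- $\lceil j/2\rceil-\sigma\sigma'$ if $j\ge2$ is even.

If $j=0$, the case $\sigma=\sigma'=1$ is forbidden. We may forbid it for all even chains, because vacating one end loses $1$ and gains at least $1$. Therefore
$$\operatorname{ind}=\sum_{\rm chains}\lceil j/2\rceil+\max_U\big(|U|-\#\{\text{odd chains with an end in }U\}\big),$$
where $U$ ranges over the sets that contain the two ends of no even chain.

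The odd chains group the vertices of degree at least $3$ into *clusters*, and the quantity to be maximized is a sum over clusters. Call a cluster *good* if its odd chains form a tree and none of them has a dead end.

If $U$ misses a vertex of a cluster, root a spanning tree at that vertex. Each vertex of $U$ in the cluster then has its own parent chain, so the cluster contributes at most $0$. If $U$ contains the whole cluster, the contribution is $1$ when the cluster is good and at most $0$ otherwise. Hence we may assume that $U$ is a union of good clusters.

The maximum is thus the independence number of a new configuration. Its half-edges are the ends of the even chains, and its vertices are the good clusters. It has size $(J+o(1))N$. Its pairing is uniform given the odd chains, by symmetry under permutations of the ends of the even chains.

To find its profile, start from a uniform end. With probability $g_k/(1-a)$, it belongs to a vertex with $k\ge2$ other half-edges. Each of these starts an even chain with probability $1/(1+a)$. Otherwise it starts an odd chain, at whose other end the exploration begins afresh. A good cluster of new degree $k+1$ has at most $k-1$ vertices, so this bounded exploration determines the profile, and it gives (7).

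Finally, consider the map $(x,y)\mapsto\big(\frac{x+ay}{1+a},\frac{ax+y}{1+a}\big)$. It has determinant $J$ and preserves $x+y$. By (7), it sends the graph of $\tilde g$ into the graph of $g$, and it sends the horizontal axis to the line $y=ax$. So it maps $\Omega(\tilde g)$ onto $\Omega(g)\cap\{y\ge ax\}$. The rest of $\Omega(g)$ is a triangle of area $\Delta$. ∎

### 3.2 The reductions as changes of coordinates

Let $g$ be any power series with nonnegative coefficients, possibly with $g(1)>1$. Call $\rho\ge0$ *admissible* if it is smaller than the radius of convergence and if
$$\tau:=1-\rho-g(\rho)>0,\qquad a:=g'(\rho)<1.$$
We then set $J_\rho(g)=\tau^2\frac{1-a}{1+a}$. We let $R_\rho g$ be the unique formal series $\tilde g$ with $\tilde g(0)=0$ and
$$\tilde g=\frac{g(\rho+\tau\zeta)-g(\rho)-a\tau\zeta}{\tau(1-a)},\qquad\text{where }\zeta=\frac{x+a\tilde g}{1+a}. \tag{8}$$
Its coefficients are nonnegative and the first two vanish. It converges near $0$ by the implicit function theorem.

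**Proposition 2.** *If $g$ is a profile and $\rho\le1-g(1)$ is admissible, then $R_\rho g$ is a profile and $\mathcal D(g)=J_\rho(g)\,\mathcal D(R_\rho g)$.*

*Proof.* Operations (D) and (L) turn $g$ into $(g(\rho+\tau x)-g(\rho))/\tau$, with a total factor $\tau^2$. We then apply (F). ∎

The map $R_\rho$ is simplest in the coordinates $v=x+y-1$ and $u=y-x$. Write the graph of $g$ as $u=F(v)$, so that $F'=(g'-1)/(g'+1)$. The point $(\rho,g(\rho))$ has coordinate $v=-t$, where $t=\tau$. By (8), the graph of $R_\rho g$ is given near $x=0$ by $u=F_t(v)$, where
$$F_t(v)=\frac{F(tv)-F(-t)}{t\,|F'(-t)|},\qquad\text{and}\qquad J_\rho(g)=t^2|F'(-t)|. \tag{9}$$
In particular $(F_t)_r=F_{tr}$, and the corresponding factors $J$ multiply.

### 3.3 The Karp–Sipser core

**Lemma 4.** *Let $g$ be a nonconstant profile and let $f=1-g$. There are $x^-\le x_*\le x^+$ with $f(x^-)=x^+$ and $f(x^+)=x^-$ such that the following hold.*

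1. *If $x^-=x^+$, then $\mathcal D(g)=0$. This case cannot occur if $g'(x_*)>1$.*
2. *If $x^-<x^+$ and $g'(x^-)<1$, then $R_{x^-}g$ is a profile and $\mathcal D(g)=J_{x^-}(g)\,\mathcal D(R_{x^-}g)$.*

*Proof.* For $l<x_*<r$, set
$$g_{l,r}(x)=\frac{g(l+(r-l)x)-1+r}{r-l},$$
so that $g_{0,1}=g$. Suppose that $g_{l,r}$ is a profile. Operation (L) replaces $r$ by $f(l)$, and operation (D) with the largest possible $\rho$ replaces $l$ by $f(r)$. The inequalities $l<x_*<r$ are preserved because $f$ is strictly decreasing.

Alternating the two operations, we obtain nested intervals with $\mathcal D(g)=(r-l)^2\mathcal D(g_{l,r})$. They converge to an interval $[x^-,x^+]$ whose ends are exchanged by $f$.

If this interval is a point, then $\mathcal D(g)=0$. The successive endpoints form an orbit of $f$ that avoids $x_*$, so they cannot converge to $x_*$ when $|f'(x_*)|>1$.

Otherwise, put $\tau=x^+-x^-=1-x^--g(x^-)$. The profiles $g_{l,r}$ converge coefficientwise to $(g(x^-+\tau x)-g(x^-))/\tau$. We pass to the limit using (4), and then apply (F). ∎

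## 4 Renormalization near the threshold

This section proves Theorem 3, except for the bound $\kappa\ge1/6$. We fix a sequence $(p^j)$ as in the theorem and write $g=g_{p^j}$, dropping the index. Throughout, $j$ is large. Constants may depend on the sequence, but not on $j$ or on the scale $t$.

### 4.1 The zoomed profiles are close to a parabola

Let $u=F(v)$ be the graph of $g$, and set $\theta=F'(0)$ and $\beta=F''(0)$. By Scheffé's lemma, $g\to g_p$ uniformly on the closed unit disc. Since $0<x_*<1$, the function $F$ converges with all its derivatives on a fixed neighbourhood of $0$. Differentiating $F'=(g'-1)/(g'+1)$ gives
$$\theta\sim\frac{\varepsilon_j}2,\qquad\beta\to\frac{g_p''(x_*)}4>0,\qquad F'''(0)\to\frac{2g_p'''(x_*)-3g_p''(x_*)^2}{16}<0.$$

Let $x^\pm$ be given by Lemma 4, and let $t_0=x^+-x^->0$. Limit points of $x^\pm$ are fixed by the second iterate of $1-g_p$, so $t_0\to0$. The points of the graph above $x^\pm$ have $v=\pm t_0$ and the same value of $u$. Hence
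$$0=F(t_0)-F(-t_0)=2\theta t_0+\big(\tfrac13F'''(0)+o(1)\big)t_0^3,$$
which shows that $t_0^2$ is of order $\theta$.

With each scale $t\le t_0$ we associate
$$\eta=\frac\theta{\beta t},\qquad s=\eta^{1/3},\qquad d=\Big\lfloor\frac1{4s^2}\Big\rfloor.$$
We only consider scales with $\eta\le\eta_0$, where $\eta_0$ is a small constant. Note that $\eta(t_0)\to0$, and that $t\le C\eta$ because $t^2\le C\theta$.

Taylor's formula gives $F'(-t)=-\beta t(1-\eta+O(t))<0$. So the abscissa $\rho$ of the point $v=-t$ is admissible, and we may define
$$G_t=R_\rho g,\qquad M(t)=\frac{\beta^2}{\theta^3}J_\rho(g).$$
By (9) and Taylor's formula again,
$$M(t)=\frac{1-\eta+O(t)}{\eta^3},\qquad \|F_t-\Pi_\eta\|_{C^1([-1,1])}=O(t),\qquad\text{where }\Pi_\eta(v)=\frac{\frac12(v^2-1)+\eta(v+1)}{1-\eta}. \tag{10}$$
In particular $M(t)=O(s^{-9})$, and $F_t$ is within $O(s^3)$ of $\frac12(v^2-1)$ in $C^1$ norm.

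By Lemma 4, the series $G_{t_0}$ is a profile and
$$\beta^2\theta^{-3}\,\mathcal D(g)=M(t_0)\,\mathcal D(G_{t_0}). \tag{11}$$
For $t<t_0$, the series $G_t$ need not be a profile, since its total mass may exceed $1$. Truncation removes this excess and leaves enough dead half-edges for the next step.

**Lemma 5.** *If $\eta_0$ is small enough, then*
$$G_t(9/10)\le1,\qquad G_t^{[d]}(4/5)\ge1/4,\qquad G_t^{[2d]}(1)\le1-s/4.$$

*Proof.* For $r\in[s,1]$, the point of the curve $u=F_t(v)$ with $v=1-2r$ satisfies
$$x=1-r^2+O(s^3),\qquad y=(1-r)^2+O(s^3),\qquad F_t'(v)=1-2r+O(s^3)<1.$$
Since $\mathrm dx/\mathrm dv=(1-F_t')/2>0$, this arc is the graph of a real-analytic function on an interval $[0,x_s]$, where $x_s=1-s^2+O(s^3)$. This function agrees with $G_t$ near $0$. The coefficients of $G_t$ are nonnegative, so by Pringsheim's theorem the series converges and equals this function on all of $[0,x_s]$.

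It follows that $G_t(x)\to(1-\sqrt{1-x})^2$ uniformly on $[0,9/10]$ as $s\to0$. The limit is smaller than $1$ at $9/10$ and larger than $0.3$ at $4/5$. Since $G_t(4/5)-G_t^{[d]}(4/5)\le(8/9)^d\,G_t(9/10)$, the first two claims follow.

For the third claim, we use
$$G_t(x_s)=1-2s+O(s^2),\qquad G_t'(x_s)=\frac{1+F_t'(1-2s)}{1-F_t'(1-2s)}=\frac1s+O(1),\qquad x_s^{-2d}\le\sqrt{\mathrm e}+O(s).$$
For $k<2d$ we have $1-x_s^k\le k(1-x_s)\le(1-x_s)\,x_s^{-2d}\,kx_s^{k-1}$. Hence
$$G_t^{[2d]}(1)\le G_t(x_s)+(1-x_s)\,x_s^{-2d}\,G_t'(x_s)\le1-(2-\sqrt{\mathrm e})s+O(s^2).$$
We conclude because $2-\sqrt{\mathrm e}>1/4$. ∎

### 4.2 One step of the renormalization

By Lemma 5, the truncation $G_t^{[d]}$ is a profile. We define the *normalized defect at scale $t$* by
$$K(t)=M(t)\,\mathcal D\big(G_t^{[d]}\big).$$
For $X,Y\ge0$, we write $X\approx Y$ if $\big|\log\frac{1+X}{1+Y}\big|\le Cs^2$, where $s=s(t)$.

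**Proposition 3.** *If $t(1-s/4)\le t'\le t\le t_0$ and $\eta(t')\le\eta_0$, then $K(t)\approx K(t')$. Moreover, $\beta^2\theta^{-3}\mathcal D(g)\approx K(t_0)$, with $s=s(t_0)$.*

*Proof.* Write $M=M(t)$, $M'=M(t')$ and $d'=d(t')$, so that $d/2\le d'\le d$. Both $M$ and $M'$ are $O(s^{-9})$, and $s^{-9}\mathrm e^{-\gamma d'}=O(s^2)$. Lemma 2 therefore gives
$$M\mathcal D(h)\approx M\mathcal D(h^{[d]}),\qquad M'\mathcal D(h)\approx M'\mathcal D(h^{[d']}) \tag{12}$$
for any profile $h$ whose truncation is at least $1/5$ at the point $4/5$. Together with (11) and Lemma 5, this proves the second claim.

For the first claim, set $G=G_t$ and $H=G^{[2d]}$. Let $\rho$ be the abscissa of the point $v=-t'/t$ on the graph of $G$. By (9), we have $R_\rho G=G_{t'}$ and $MJ_\rho(G)=M'$. By Lemma 5,
$$\rho\le\rho+G(\rho)=1-t'/t\le s/4\le1-H(1).$$
So Proposition 2 applies to the profile $H$ and to $\rho$.

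We now compare $R_\rho H$ with $R_\rho G$. The $k$-th coefficient of $G$ is at most $(10/9)^k$ by Lemma 5, and it vanishes for $k\le1$. On the complex disc $|z|\le1/50$, we deduce that
$$|G|,|H|\le2|z|^2,\qquad|G'|,|H'|\le3|z|,\qquad|G-H|+|G'-H'|\le C\,40^{-2d}.$$
In particular, $J_\rho(H)=J_\rho(G)(1+O(40^{-2d}))$.

We may assume that $\rho\le1/100$. For a complex number $x$ with $|x|\le1/100$, view the right-hand side of (8) as a function of $\tilde g$. For both $G$ and $H$, it maps the disc $|\tilde g|\le1/100$ into itself and is $\frac12$-Lipschitz there. The two maps differ by $O(40^{-2d})$, and hence so do their fixed points.

These fixed points are analytic in $x$ and equal $R_\rho G(x)$ and $R_\rho H(x)$. Cauchy's estimate gives
$$\sum_{k<d'}\big|(R_\rho H)_k-(G_{t'})_k\big|\le C\,40^{-2d}\,100^d=C\,16^{-d}. \tag{13}$$
By Lemma 5, this also shows that $(R_\rho H)^{[d']}(4/5)\ge1/5$.

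We now use successively (12), Proposition 2, the estimate on $J_\rho(H)$, (12) again, and (4) with (13):
$$\begin{aligned}K(t)=M\mathcal D(H^{[d]})&\approx M\mathcal D(H)=MJ_\rho(H)\,\mathcal D(R_\rho H)\\&\approx M'\mathcal D(R_\rho H)\approx M'\mathcal D\big((R_\rho H)^{[d']}\big)\approx M'\mathcal D\big(G_{t'}^{[d']}\big)=K(t').\end{aligned}$$
This proves the proposition. ∎

### 4.3 Summing over the scales

*Proof of Theorem 3.* Fix $\eta\le\eta_0$ and let $t_\eta=\theta/(\beta\eta)$. For large $j$, we have $t_\eta<t_0$. We go from $t_0$ to $t_\eta$ through the scales
$$t_{i+1}=\max\big(t_\eta,\ t_i(1-s_i/4)\big),\qquad s_i=s(t_i).$$
Except at the last step, $s_{i+1}=s_i(1-s_i/4)^{-1/3}\ge s_i+s_i^2/12$. The sum of the $s_i^2$ over all steps is therefore at most $13\eta^{1/3}$, however many steps there are. Proposition 3 yields
$$\Big|\log\big(1+\beta^2\theta^{-3}\mathcal D(g)\big)-\log\big(1+K(t_\eta)\big)\Big|\le C\eta^{1/3}. \tag{14}$$

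Now let $j\to\infty$ with $\eta$ fixed. Then $t_\eta\to0$, so every derivative of $F_{t_\eta}$ at $-1$ converges to the corresponding derivative of $\Pi_\eta$. Each coefficient of $G_{t_\eta}$ is a continuous function of finitely many of these derivatives. Hence $G_{t_\eta}$ converges coefficientwise to the series $G^\eta$ whose graph near the origin is $u=\Pi_\eta(v)$.

The integer $d$ depends only on $\eta$. By (4) and (10), we obtain
$$K(t_\eta)\longrightarrow k(\eta):=\frac{1-\eta}{\eta^3}\,\mathcal D\big((G^\eta)^{[d]}\big).$$
This number is finite and does not depend on the sequence $(p^j)$.

By (14), all the limit points of $\log(1+\beta^2\theta^{-3}\mathcal D(g))$ lie within $C\eta^{1/3}$ of $\log(1+k(\eta))$. This holds for every small $\eta$. Therefore $\beta^2\theta^{-3}\mathcal D(g)$ converges to a finite limit, and this limit equals $\lim_{\eta\to0}k(\eta)$. We define
$$\kappa=2\lim_{\eta\to0}k(\eta).$$
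Since $\theta^3/\beta^2\sim2\varepsilon_j^3/g_p''(x_*)^2$ and $\alpha_{\rm KS}(p^j)-\alpha(p^j)=\bar p^{\,j}\mathcal D(g)$, the asymptotic formula follows. The bound $\kappa\ge1/6$ is proved in Section 5.1. ∎

## 5 Back to Erdős–Rényi graphs

### 5.1 The third-order transition

The graph $\mathrm G[n,c/n]$ can be coupled with the multigraph made of $\lfloor cn/2\rfloor$ independent uniform edges so that they differ by $o(n)$ edges on average. Given its degrees, this multigraph is a configuration model, and its degree distribution converges to the Poisson law. Writing $g_c(x)=\mathrm e^{c(x-1)}$, we get
$$\alpha(c)=\mathrm e^{-c}+c\,\mathcal I(g_c),\qquad\alpha_{\rm KS}(c)=\mathrm e^{-c}+c\,\mathcal A(g_c).$$
For unit weights, Proposition 1 becomes
$$\alpha(c)\le\mathcal E_m\big[(1-S)_+\big]-\frac c2\,\mathcal E_m\big[-\min(\xi_1,\xi_2)\big], \tag{15}$$
where $\mathbb E'$ does not integrate the Poisson variable $P$. Taking $\omega=\xi$ gives $\alpha(c)\le\alpha_{\rm RS}(c)$.

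*Proof of Theorem 1.* We have $x_*=1-W/c$, and the first three derivatives of $g_c$ at $x_*$ are $W$, $cW$ and $c^2W$.

Suppose that $1-g_c$ exchanges two points $x^-<x^+$. Then $a=c(1-x^-)$ and $b=c(1-x^+)$ satisfy $a=c\mathrm e^{-b}$ and $b=c\mathrm e^{-a}$. Writing $a-b=2r>0$, we find
$$\log c=\log\frac r{\sinh r}+r\coth r.$$
The right-hand side tends to $1$ as $r\to0$, and its derivative is $1/r-r/\sinh^2r>0$. Hence $c>\mathrm e$.

By Lemma 4, this recovers $\alpha(c)=\alpha_{\rm KS}(c)$ for $c\le\mathrm e$. It also shows that the Poisson law with mean $\mathrm e$ is critical. Since $W-1\sim(c-\mathrm e)/(2\mathrm e)$, Theorem 3 gives
$$\alpha_{\rm KS}(c)-\alpha(c)=(\kappa+o(1))\frac{(W-1)^3}{\mathrm e}=(\kappa+o(1))\frac{(c-\mathrm e)^3}{8\mathrm e^4}.$$

Now let $c>\mathrm e$ and $L=\log c$. Let $\pi$ have mass $1/c$ at $1$, mass $(L-1)/c$ at $1/2$, and the remaining mass at $0$. Then
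$$\alpha(c)\le\Phi_c(\pi)=\frac{L+1}{2c}+\frac{L^2+1}{4c}=\frac{(1+L)^2+2}{4c}.$$
Using $L=W+\log W$ and differentiating in $W$, we check that
$$\alpha_{\rm KS}(c)-\Phi_c(\pi)=\frac1{2c}\int_1^W\Big(1+\frac1w\Big)(w-1-\log w)\,\mathrm dw.$$
This is positive for every $c>\mathrm e$, and it is equivalent to $(W-1)^3/(6\mathrm e)$ as $c\downarrow\mathrm e$. Hence $\kappa\ge1/6$. ∎

### 5.2 Instability of all replica symmetric solutions

For $c\le\mathrm e$, we have $\alpha\le\alpha_{\rm RS}\le\alpha_{\rm KS}=\alpha$, which is the first assertion of Theorem 2. From now on, we fix $c>\mathrm e$.

The functional $\Phi_c$ is weakly continuous, so it has a minimizer $\pi$. Let $\nu$ be the restriction of $c\pi$ to $(0,1]$, and let $h=(1-S)_+$. We will often use that, for $x\ge0$,
$$(1-S-x)_+=(h-x)_+=h-\min(h,x).$$

**Lemma 6.** *The variable $h$ has law $\pi$, and $\int x\,\nu(\mathrm dx)>1$. The support of $\pi$ is either $[0,1]$ or $\{0,\frac1K,\dots,1\}$ for some integer $K\ge1$.*

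*Proof.* Let $\pi'$ be the law of $h$. The derivative of $\Phi_c((1-\delta)\pi+\delta\pi')$ at $\delta=0$ is
$$-c\iint\min(x,x')\,(\pi'-\pi)(\mathrm dx)\,(\pi'-\pi)(\mathrm dx')=-c\int_0^1\big(\pi'((t,1])-\pi((t,1])\big)^2\mathrm dt.$$
By minimality, $\pi'=\pi$.

The Mecke formula for the compound Poisson variable $S$ gives
$$\mathbb E[S(1-S)_+]=\int x'\,\mathbb E[(1-S-x')_+]\,\nu(\mathrm dx').$$
Since $h$ has law $\pi$, this reads
$$\int x'(1-x')\,\nu(\mathrm dx')=\iint x'(x-x')_+\,\nu(\mathrm dx)\,\nu(\mathrm dx').$$
We have $(x-x')_+\le x(1-x')$, with strict inequality on $(0,1)^2$. If $\nu((0,1))>0$, it follows that $\int x\,\nu(\mathrm dx)>1$. Otherwise $\nu=w\delta_1$ with $w=c\mathrm e^{-w}$, so $\int x\,\nu(\mathrm dx)=W>1$.

Finally, the support contains $1$, because $S=0$ with positive probability. It therefore also contains $0$. It is stable under $(x,x')\mapsto(1-x-x')_+$, hence under $x\mapsto1-x$, and hence under nonnegative differences. A closed subset of $[0,1]$ with these properties has one of the two stated forms. ∎

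*Proof of Theorem 2, item 1.* Let $\Lambda$ be a probability measure on $[0,1]^2$ with a bounded density with respect to $\pi\otimes\pi$. Let $\bar\pi$ be the average of its two marginals. For small $\delta>0$, we define a trial field as follows.

- With probability $\delta$, the label is a pair $(a,b)$ with law $\Lambda$, and $\xi$ is $a$ or $b$ with equal probabilities.
- Otherwise, the label is a single point with law $(\pi-\delta\bar\pi)/(1-\delta)$, and $\xi$ equals this point.

Then $\xi$ has law $\pi$. Two copies $(\xi,\xi')$ that are independent given the label have joint law
$$\mu_\delta=\mu_0-\frac\delta4\chi,\qquad\chi=\int(\delta_a-\delta_b)^{\otimes2}\,\Lambda(\mathrm da,\mathrm db),$$
where $\mu_0$ is the diagonal coupling of $\pi$. Both marginals of $\chi$ vanish.

For i.i.d. pairs $(\xi_i,\xi_i')$ with law $\mu$, let $S'=\xi'_1+\dots+\xi'_P$ and set
$$\Gamma(\mu)=\mathbb E\big[(1-S)_+(1-S')_+\big]-\frac c2\,\mathbb E\big[\min(\xi_1,\xi_2)\min(\xi_1',\xi_2')\big].$$
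As $m\to0$, we have $\mathcal E_m[X]=\mathbb E[X]+\frac m2\mathbb E\big[X^2-(\mathbb E'X)^2\big]+O(m^2)$ for bounded $X$. So (15) gives
$$\alpha(c)\le\alpha_{\rm RS}(c)-\frac m2\big(\Gamma(\mu_\delta)-\Gamma(\mu_0)\big)+O(m^2).$$
It is enough to find $\Lambda$ and $\delta$ such that $\Gamma(\mu_\delta)>\Gamma(\mu_0)$.

**Expansion in $\delta$.** The law of $(S,S')$ under $\mu_\delta$ is its law under $\mu_0$ convolved with $\sum_k(-c\delta/4)^k\chi^{*k}/k!$. The coefficient of $\delta$ in $\Gamma(\mu_\delta)$ is thus
$$-\frac c4\,\mathbb E\int(h-x)_+(h-x')_+\,\chi(\mathrm dx,\mathrm dx')+\frac c4\,\mathbb E\int\min(\xi_1,x)\min(\xi_1,x')\,\chi(\mathrm dx,\mathrm dx').$$
This is zero, because $h$ has law $\pi$ and the marginals of $\chi$ vanish.

For the second order, let $I_1,I_2$ be independent intervals whose endpoints $(a_1,b_1)$ and $(a_2,b_2)$ have law $\Lambda$. Integrating $(h-x_1-x_2)_+$ against $(\delta_{a_1}-\delta_{b_1})\otimes(\delta_{a_2}-\delta_{b_2})$ gives $\pm|I_1\cap(h-I_2)|$. Integrating $\min(x_1,x_2)$ gives $\pm|I_1\cap I_2|$. Therefore
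$$\Gamma(\mu_\delta)-\Gamma(\mu_0)=\frac{c\delta^2}{32}\,\mathcal Q(\Lambda)+O(\delta^3),$$
where
$$\mathcal Q(\Lambda)=\int\mathbb E\big[|I_1\cap(x-I_2)|^2\big]\,\nu(\mathrm dx)-\mathbb E\big[|I_1\cap I_2|^2\big].$$

**Choice of $\Lambda$.** The functional $\mathcal Q$ is weakly continuous. Any law on $(\operatorname{supp}\pi)^2$ is a weak limit of laws with bounded density with respect to $\pi\otimes\pi$. So it suffices to find any law $\Lambda$ on $(\operatorname{supp}\pi)^2$ with $\mathcal Q(\Lambda)>0$. We use the two cases of Lemma 6.

If the support is $\{0,\frac1K,\dots,1\}$, take $I_1,I_2$ uniform among the $K$ intervals between consecutive points. For $x=i/K$, exactly $i$ of the $K^2$ pairs satisfy $I_1=x-I_2$, and the other pairs contribute nothing. Hence
$$\mathcal Q=K^{-3}\Big(\int x\,\nu(\mathrm dx)-1\Big)>0.$$

If the support is $[0,1]$, take $I_i=[a_i,a_i+r]$ with $a_i$ uniform on $[0,1-r]$. Then
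$$|I_1\cap I_2|=(r-|a_1-a_2|)_+,\qquad|I_1\cap(x-I_2)|=(r-|a_1+a_2+r-x|)_+.$$
The density of $a_1-a_2$ is $1+O(r)$ on $[-r,r]$. The density of $a_1+a_2$ is $x+O(r)$ on $[x-2r,x]$, uniformly in $x\in[0,1]$. Hence
$$\mathcal Q=\frac23r^3\Big(\int x\,\nu(\mathrm dx)-1+O(r)\Big),$$
which is positive for small $r$. ∎

### 5.3 Long-range correlations and the backbone

Both remaining items follow from the cavity scheme of [ASS03]. Write $G_n=\mathrm G[n,c/n]$ and $G_n^-=\mathrm G[n,c/(n+1)]$.

We obtain $G_{n+1}$ from $G_n^-$ by adding a vertex joined to an asymptotically Poisson$(c)$ number of uniform vertices. We obtain $G_n$ from $G_n^-$ by adding an asymptotically Poisson$(c/2)$ number of uniform edges.

The graph $G_n^-$ is within $o(1)$ of $G_n$ in total variation, and this remains true after adding a bounded number of uniform edges. Indeed, these graphs are uniform given their number of edges, and the law of this number is shifted by $O(1)$ while it fluctuates on the scale $\sqrt n$. For the same reason, deleting $k$ uniform vertices from $G_n^-$ gives a graph within $o(1)$ of $G_{n-k}$.

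*Proof of Theorem 2, item 2.* Fix $\lambda$ and suppose that the $\limsup$ is zero. Let $\Sigma$ be the covariance matrix of the spins on $G_n^-$. For any function $X$ of the spins with values in $[0,1]$, the Cauchy–Schwarz inequality gives
$$\frac1n\sum_i\operatorname{Cov}(\sigma_i,X)^2\le\frac{\|\Sigma\|_{\rm op}}n\le\Big(\frac1{n^2}\sum_{i,j}\Sigma_{ij}^2\Big)^{1/2}.$$
The right-hand side tends to $0$ in probability. By induction, the spins at any fixed number of uniform vertices $i_1,i_2,\dots$ are asymptotically independent, as observed in [BCO16].

Let $Z$ denote the partition function, and let $p_i$ be the probability that $i$ is occupied in $G_n^-$. Adding a vertex multiplies $Z$ by $1+\lambda\,\mathbb P(\text{its neighbours are vacant})$. Adding $k$ edges multiplies $Z$ by the probability that none of them has both ends occupied, which is at least $(1+\lambda)^{-k}$. Therefore
$$\mathbb E\log Z(G_{n+1})-\mathbb E\log Z(G_n)=\mathbb E\log\Big(1+\lambda\prod_{l\le P}(1-p_{i_l})\Big)-\frac c2\,\mathbb E\log(1-p_{i_1}p_{i_2})+o(1).$$

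Put $L=\log(1+\lambda)$. Since $p_i\le\lambda/(1+\lambda)$, we can write $1-p_{i_l}=\mathrm e^{-L\xi_l}$ with $\xi_l\in[0,1]$. Given the graph, the $\xi_l$ are i.i.d. Moreover,
$$\log(1+\lambda\mathrm e^{-LS})\ge L(1-S)_+,\qquad1-p_{i_1}p_{i_2}\le2\mathrm e^{-L\min(\xi_1,\xi_2)}.$$
So the increments of $\mathbb E\log Z(G_n)$ are at least $L\alpha_{\rm RS}(c)-\frac c2\log2-o(1)$.

On the other hand, $Z(G_n)\le2^n\mathrm e^{L\operatorname{ind}(G_n)}$. Summing the increments, we obtain
$$L\big(\alpha_{\rm RS}(c)-\alpha(c)\big)\le(1+c/2)\log2.$$
By item 1, this is impossible when $\lambda$ is large. ∎

*Proof of Theorem 2, item 3.* We use three elementary facts.

- A new edge lowers $\operatorname{ind}$ by $1$ if both its ends are in the backbone, and leaves it unchanged otherwise.
- A new vertex raises $\operatorname{ind}$ by $1$ exactly when it lies in the new backbone. This happens if and only if some old maximum independent set avoids all its neighbours.
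- Deleting a vertex outside the backbone preserves $\operatorname{ind}$ and can only enlarge the backbone.

Suppose that $\operatorname{Var}(b_n)\to0$, and let $\bar b_n=\mathbb E[b_n]$. The first two facts give
$$\mathbb E[\operatorname{ind}(G_{n+1})]-\mathbb E[\operatorname{ind}(G_n)]=\bar b_{n+1}+\frac c2\,\bar b_n^2+o(1). \tag{16}$$

Since $\bar b_n\le\alpha(c)+o(1)$ and $\alpha(c)<1$, a uniform vertex lies outside the backbone with probability bounded away from $0$. The third fact then gives $\bar b_{n-1}\ge\bar b_n-o(1)$. As the sequence is bounded, $|\bar b_n-\bar b_{n-1}|$ tends to $0$ in the Cesàro sense. Hence there is a set $\mathcal N$ of integers, of density $1$, along which $\bar b_{n+1}-\bar b_{n-k}\to0$ for every fixed $k\ge0$.

Let $n\to\infty$ in $\mathcal N$. Take $k$ uniform vertices of $G_n^-$, condition them to lie outside its backbone, and delete them one by one. As long as each deleted vertex is outside the current backbone, the backbone grows, while its density stays equal to $\bar b_n+o(1)$ with high probability. It therefore gains only $o(n)$ vertices, and the next vertex is also outside it with high probability.

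So with high probability, some maximum independent set avoids all $k$ vertices. By the second fact,
$$\bar b_{n+1}=\mathbb E\big[(1-\bar b_n)^P\big]+o(1)=\mathrm e^{-c\bar b_n}+o(1).$$
It follows that $\bar b_n\to W/c$ along $\mathcal N$, and the right-hand side of (16) tends to $\alpha_{\rm KS}(c)$ along $\mathcal N$. The increments in (16) are bounded, so averaging them gives $\alpha(c)=\alpha_{\rm KS}(c)$. This contradicts Theorem 1. ∎
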